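# The possible shapes of BNS invariants and fibred cones

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which sets are Bieri–Neumann–Strebel invariants of finitely presented groups: exactly the effectively open cones. We determine which sets are fibred cones of closed manifolds: exactly the symmetric effectively open cones, all of which occur for aspherical manifolds. We also disprove Kielak's conjectured extension of Agol's virtual fibring criterion to closed aspherical manifolds.

## 1. Introduction

The *fibred cone* $\mathcal F(M)\subset H^1(M;\mathbb R)$ of a closed connected smooth manifold is the set of classes of nowhere-vanishing closed 1-forms. Its integral points are the classes of fibrations over the circle.

### Previous results

Thurston [Th] proved that in dimension 3 the fibred cone is a finite union of open rational polyhedral cones. Bieri, Neumann and Strebel [BNS] identified it with their invariant $\Sigma^1(\pi_1M)$. Rational polyhedrality of $\Sigma^1$ also holds for metabelian groups [BG]. Kielak [K1] proved it for descending HNN extensions of free groups, for agrarian groups of deficiency one, and for agrarian $PD_3$-groups of type F. Recent positive results in this direction are [FL] and [JKS].

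Rationality can fail: for some finitely presented groups, the complement of $\Sigma^1$ is a pair of irrational rays [BNS, SZ]. Realisation results were known for rational polyhedral sets, and for general open sets if finite presentability is given up [BNS, BS]. I know of no earlier finitely presented group with non-polyhedral $\Sigma^1$, and no earlier non-polyhedral fibred cone.

Agol [Ag1] proved that closed irreducible 3-manifolds with infinite RFRS fundamental group virtually fibre. In higher dimensions, mod $p$ homology growth is an obstruction [AOS]. Kielak [K2] conjectured that a closed aspherical manifold with RFRS fundamental group virtually fibres if and only if its $L^2$-Betti numbers vanish over all fields. A homological version was proved by Fisher, Italiano and Kielak [FIK].

### New results

A *cone* is a subset of $\mathbb R^n\setminus\{0\}$ invariant under positive scalars. It is *effectively open* if it is the union of a recursively enumerable family of open rational boxes. Equivalently, it is the union of a recursively enumerable family of sets
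$$U(\Omega)=\{\varphi:\varphi(s)>0\text{ for all }s\in\Omega\},\qquad \Omega\subset\mathbb Z^n\text{ finite and non-empty}.$$
The equalities below are with respect to some isomorphism $H^1(-;\mathbb Z)\cong\mathbb Z^n$.

**Theorem A.** *For a cone $U$, the following are equivalent.*

- *(a) $U$ is effectively open.*
- *(b) $U=\Sigma^1(G)$ for a finitely presented group $G$.*
- *(c) $U=\Sigma^1(G)$ for a finitely presented torsion-free $C'(1/6)$ group $G$.*
- *(d) For any given $2\le k\le\infty$, $U=\Sigma^k(G)$ for a group $G$ of type F.*
- *(e) For any given $2\le k<\infty$, $U=\Sigma^k(G;\mathbb Z)$ for a group $G$ of type F.*

The groups in (c) are hyperbolic, of type F and virtually special [Wi, Ag2]. They therefore satisfy the Atiyah conjecture [Sc] and are agrarian. So these hypotheses alone place no restriction on the shape of $\Sigma^1$.

**Theorem B.** *A cone $U\subset\mathbb R^n$ is the fibred cone of a closed smooth manifold if and only if it is effectively open and $U=-U$. The manifold can be chosen aspherical, of dimension $O(n^2)$.*

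Thus the fibred cone of a closed aspherical manifold can be round, can have infinitely many components, or can omit exactly a Cantor set of directions. It can contain every non-zero integral class and still have arbitrarily small solid angle. There is also a fixed closed aspherical manifold with $b_1=2$ for which it is undecidable whether a given integral class fibres.

**Theorem C.** *There is a closed aspherical smooth manifold $M$ whose fundamental group $G$ has the following properties.*

1. *$G$ is RFRS.*
2. *$G$ maps onto $\mathbb Z$ with kernel of type FP. In particular, its $L^2$-Betti numbers vanish over all fields.*
3. *No finite-index subgroup of $G$ maps onto $\mathbb Z$ with finitely presented kernel. In particular, $M$ does not virtually fibre.*

*Property 3 also holds for the right-angled Artin group $A_L$ of every finite connected flag complex $L$ with $\pi_1L\ne1$.*

This disproves Kielak's conjecture. The last statement settles the case of a question of Zaremsky left open in [FHL, §5].

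### Method

We encode $U$ in a ring of operators built from discrete half-spaces, an idea suggested by non-expansive directions in symbolic dynamics [Ho]. The Steinberg relations and Higman's theorem then give a finite presentation (§3). A variant of the constructions of Bestvina–Brady [BB] and Leary [Le] moves this information into $\Sigma^2$ while making the Novikov homology vanish (§4). Damian [Dam] earlier used Bestvina–Brady groups to obstruct fibring. Finally, we perform Davis's reflection trick [Dav] along faces that are tori rather than discs, which creates no new Novikov homology (§5).

## 2. Preliminaries

Write $H=\mathbb Z^n$ and $T=\mathbb R^n/\mathbb Z^n$.

Let $X$ be a finite complex and $\xi\in H^1(X;\mathbb R)$. On the universal cover of each component, choose a continuous *height* $h$ with $h(gx)=h(x)+\xi(g)$. Following [FGS], $\xi\in\Sigma^k(X)$ if some cellular homotopy of the $k$-skeleton in $X$, starting at the inclusion, raises all heights by at least some $\varepsilon>0$. By iteration the gain can be made arbitrarily large, while no point ever drops by more than a fixed constant $c$. We call $X$ *$\xi$-movable* if $\xi\in\Sigma^\infty(X)$.

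We use the following standard facts [BR, FGS, Re].

**(S1)** $\Sigma^k(X)$ is an open cone and a homotopy invariant. Membership passes to retracts, and from $X$ to $X\times X'$. A torus on which $\xi\neq0$ is movable. A closed manifold is movable for every class in its fibred cone.

**(S2)** $\Sigma^k(X)=\Sigma^k(\pi_1X)$ if $k=1$ or $X$ is aspherical.

**(S3)** Let $\widehat{\mathbb ZG}$ be the Novikov ring of sums with finitely many terms below each height. For $G$ of type F, $\xi\in\Sigma^k(G;\mathbb Z)$ if and only if $H_i(G;\widehat{\mathbb ZG})=0$ for $i\le k$. The Novikov chain complex of a movable complex $X$ is contractible. It therefore stays acyclic over the Novikov ring of any group to which $\pi_1X$ maps compatibly with $\xi$.

**(S4)** For $G$ of type F and $k\geq2$, we have $\Sigma^k(G)=\Sigma^2(G)\cap\Sigma^k(G;\mathbb Z)$. The kernel of an epimorphism $\xi:G\to\mathbb Z$ is finitely presented if and only if $\pm\xi\in\Sigma^2(G)$. It is of type FP if and only if $\pm\xi\in\Sigma^\infty(G;\mathbb Z)$.

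**Lemma 1.** *Let $X=X_1\cup X_2$. If the restrictions of $\xi$ lie in $\Sigma^k(X_1)$, $\Sigma^k(X_2)$ and $\Sigma^{k-1}(X_1\cap X_2)$, then $\xi\in\Sigma^k(X)$. In particular, a finite union of subcomplexes is movable if they and all their non-empty intersections are movable.*

*Proof.* We build the homotopy over $X^{(j)}$ by induction on $j\le k$. For $j<k$ we require it to preserve $X_1$, $X_2$ and $X_1\cap X_2$.

Iterate the homotopy on $X^{(j-1)}$ until its gain $N$ is large. Given a $j$-cell, let $D=X_1\cap X_2$ if this contains the cell and $j<k$. Otherwise let $D$ be an $X_i$ containing it. The cell and the track of its boundary form a $j$-disc in $D$ whose boundary has been raised by $N$. Push this disc far upwards in $D$, and join it to its old boundary by the track of that boundary.

The new disc is homotopic in $D$ to the old one, relative to the boundary. It lies at least $N-c'$ above the cell, where $c'$ does not depend on $N$. Cellular approximation changes heights by a bounded amount, so this extends the homotopy. ∎

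For a vertex $v$ of a simplicial complex $Z$, let $D_v$ be the set of points whose $v$-th barycentric coordinate is maximal. The intersection $D_\sigma=\bigcap_{v\in\sigma}D_v$ is non-empty exactly when $\sigma$ is a simplex. It is then a cone with apex the barycentre $\hat\sigma$.

**Lemma 2.** *Let $\Phi:X\to Z$ be a simplicial map of finite complexes. Then $\Phi$ is a product over each open simplex, and $\Phi^{-1}(D_\sigma)$ deformation retracts onto $\Phi^{-1}(\hat\sigma)$. If all fibres are $\xi$-movable, so is $X$.*

*Proof.* A point over $\sum t_vv$ has the form $\sum t_vx_v$ with $\Phi(x_v)=v$. Varying the $t_v$ linearly proves the first two claims. The last follows from Lemma 1. ∎

The next lemma gives necessity in Theorems A and B.

**Lemma 3.** *The following cones are effectively open: $\Sigma^k(X)$ for a finite connected complex $X$; $\Sigma^k(G;\mathbb Z)$ for $G$ of type F; and $\mathcal F(M)$ for a closed smooth manifold $M$.*

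*Proof.* Take $X$ simplicial, and define heights using a rational PL map $X\to T$. Enumerate the homotopies of $X^{(k)}$ that are simplicial on rational subdivisions. Each raises heights precisely for the classes in a computable set $U(\Omega)$. By simplicial approximation, these sets cover $\Sigma^k(X)$.

Next, $\xi\in\Sigma^k(G;\mathbb Z)$ if and only if the identity of a finite free resolution is homotopic to a chain map whose matrices in degrees $\le k$ are supported in $\{\xi>0\}$ [BR]. Such data can be enumerated, since equality in $\mathbb ZG$ is recursively enumerable.

For $\mathcal F(M)$ we use Nash's approximation argument. Write $M\subset\mathbb R^N$ as the transverse preimage of the zero section under a map from a neighbourhood to the tautological bundle over a Grassmannian. Approximate this map by a rational polynomial map followed by nearest-point projection. This lets us assume that $M$ is semialgebraic over $\mathbb Q$.

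Represent a basis of $H^1(M;\mathbb Z)$ by rational polynomial maps $M\to\mathbb R^2\setminus0$, and let $\omega_i$ be the pulled-back angle forms. By $C^1$-approximation, $\varphi\in\mathcal F(M)$ if and only if $\sum\varphi_i\omega_i+du$ is nowhere zero for some rational polynomial $u$. By Tarski's theorem, it is decidable whether a given $u$ works throughout a given rational box. ∎

## 3. Realising $\Sigma^1$

Let $Q=K\times H$ with $K$ finitely presented. We regard $\varphi\in\mathbb R^n\setminus 0$ as a character of $Q$.

A *$Q$-group* is a group with an action of $Q$, written ${}^qx$. Generators and presentations of $Q$-groups are understood equivariantly. If $P$ is a finitely presented $Q$-group, then $P\rtimes Q$ is a finitely presented group. Given a finite generating set $\mathcal X$ of the $Q$-group $P$, put
$$P_{\varphi>0}=\langle{}^qx: x\in\mathcal X,\ \varphi(q)>0\rangle .$$

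**Lemma 4.** *We have $\varphi\in\Sigma^1(P\rtimes Q)$ if and only if $\mathcal X\subset P_{\varphi>0}$.*

*Proof.* Generate $P\rtimes Q$ by $\mathcal X$ and finitely many elements of $Q$, including some $t\in H$ with $\varphi(t)>0$. Write the vertices of the Cayley graph as $yq$ with $y\in P$ and $q\in Q$. An edge either fixes $y$ or multiplies it by some ${}^qx^{\pm1}$.

If $\varphi\in\Sigma^1$, then $t$ and $xt$ are joined by a path of height at least $\varphi(t)$. Hence $x\in P_{\varphi>0}$.

Conversely, suppose $\mathcal X\subset P_{\varphi>0}$. After adding finitely many generators from $Q$, we obtain paths of positive height from $t$ to $x^{\pm1}t$. For each generator $q\in Q$ there is an edge from $t$ to $tq=qt$. So for every generator $z$ and its inverse, some path from $t$ to $zt$ lies strictly above height $\min(0,\varphi(z))$. This is the $\Sigma^1$-criterion [St, §A3]. ∎

We use the Rips construction [Ri] in the following form. Every finitely presented group is the quotient of a finitely presented torsion-free $C'(1/6)$ group by a 2-generated *perfect* normal subgroup. To make the kernel perfect, add as relators three further Rips words in its two generators, with exponent sums $(l,m)$, $(l+1,m)$ and $(l,m+1)$.

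**Proposition 5.** *Let $U$ be effectively open. There are a perfect group $K$ with a finite 2-dimensional classifying space, and a finitely presented $(K\times H)$-group $A$ with one generator $a$, satisfying $a^2=1$, such that for $\varphi\ne0$:*

1. *if $\varphi\in U$, then $a\in A_{\varphi>0}$;*
2. *if $\varphi\notin U$, there is a homomorphism $\lambda:A\to\mathbb F_2$ with $\lambda(a)=1$ and $\lambda(A_{\varphi>0})=0$.*

*Proof.* **The ring.** Write $U=\bigcup_jU(\Omega_j)$ effectively. Let $\mathcal P_j$ be the finite set of shortest paths in the standard grid on $H$ from $0$ to points of $\Omega_j$.

Let $R$ be the $\mathbb F_2$-algebra generated by a copy $\{\tau^v\}$ of the group $H$ and an idempotent $p$. We impose that the elements $p_v=\tau^vp\tau^{-v}$ commute, and that for every $j$
$$p\prod_{\gamma\in\mathcal P_j}(1-p_\gamma)=0,\qquad\text{where } p_\gamma=\prod_{v\in\gamma}p_v .\tag{1}$$
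Expanding (1) gives
$$p\in\sum_{\gamma\in\mathcal P_j}Rp_\gamma .\tag{2}$$
The ring $R$ is recursively presented. It is generated by the finite set $\mathcal R$ consisting of $1$, $p$ and the $\tau^{\pm b}$, where $b$ runs over the basis of $H$.

**The group.** Let $K_0\le GL_4(R)$ be generated by the scalars $\tau^bI$ and the elementary matrices $e_{kl}(x)$ with $x\in\mathcal R$. The relation $[e_{kl}(r),e_{lm}(r')]=e_{km}(rr')$ shows that $K_0$ contains all elementary matrices. It thus contains the permutation matrix $w$ of the transposition $(1\,3)$.

The group $K_0$ is recursively presented. By Higman's theorem [Hi] it embeds in a finitely presented group $K_1$, which we may take perfect [BDM].

Put $Q_i=K_i\times H$ and $\hat v=(\tau^vI,v)\in Q_0$. Let $A$ be the $Q_1$-group with one generator $a$ and the following finitely many relations, in which $a_v={}^{\hat v}a$:

- **(R1)** $e_{kl}(x)$ fixes $a$, for distinct $k,l\in\{2,3,4\}$ and $x\in\mathcal R$;
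- **(R2)** $e_{21}(pp_b)$ fixes $a^{-1}a_b$, for each basis vector $b$;
- **(R3)** ${}^wa={}^{e_{31}(p)}a\cdot a^{-1}$, and $a^2=1$.

**Proof of 1.** By (R1) and conjugation by $\hat v$, every $e_{32}(r)$ fixes every $a_v$. If $u,v$ are adjacent in the grid, (R2) shows that $e_{21}(p_up_v)$ fixes $a_u^{-1}a_v$. Hence so does the commutator $e_{31}(rp_up_v)$, for every $r\in R$.

Put $d_v(g)={}^ga_v\cdot a_v^{-1}$ for $g\in K_1$. If $g$ fixes $a_u^{-1}a_v$, then $d_u(g)=d_v(g)$. Following a path $\gamma$ from $0$ to $s$, we obtain
$$d_0(g)=d_s(g)\qquad\text{for all }g\in e_{31}(Rp_\gamma).$$

Now let $\varphi\in U(\Omega_j)$. The subgroup $A_{\varphi>0}$ is $K_1$-invariant and contains $a_s$ for all $s\in\Omega_j$. Consider the set $\{g\in K_1:d_0(g)\in A_{\varphi>0}\}$. It contains $e_{31}(Rp_\gamma)$ for every $\gamma\in\mathcal P_j$. It is closed under products, since $d_0(gg')={}^gd_0(g')\,d_0(g)$. By (2), it contains $e_{31}(p)$. Now (R3) gives $a\in A_{\varphi>0}$.

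**Proof of 2.** Let $Q_0$ act on the column space $R^4$ by $(g,v)\cdot x=gx\tau^{-v}$. The vector $m=(p,0,0,0)$ has $\hat v\cdot m=(p_v,0,0,0)$ and satisfies (R1)–(R3). So $a\mapsto m$ defines a $Q_1$-homomorphism from $A$ to the induced module $\mathbb ZQ_1\otimes_{\mathbb ZQ_0}R^4$.

Project onto the summand $R^4$, and then onto its first coordinate. This gives a homomorphism $\alpha:A\to(R,+)$ with
$$\alpha(a)=p,\qquad \alpha({}^{(g,v)}a)\in Rp\tau^{-v}=Rp_v .$$

Let $\varphi\notin U$. On the $\mathbb F_2$-space with basis $\{\delta_u\}_{u\in H}$, let $\tau^v\delta_u=\delta_{u+v}$, and let $p$ be the coordinate projection onto $\{u:\varphi(u)\ge0\}$. Then $p_v$ is the projection onto $\{u:\varphi(u)\ge\varphi(v)\}$.

For each $j$, some $s\in\Omega_j$ has $\varphi(s)\le0$. Order the steps of a shortest path from $0$ to $s$ by increasing $\varphi$-value. The resulting path $\gamma$ stays in $\{\varphi\le0\}$, so $p_\gamma$ acts as $p$. Thus (1) holds, and we have an $R$-module.

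Let $\lambda(x)$ be the coefficient of $\delta_0$ in $\alpha(x)\delta_0$. This works, because $p\delta_0=\delta_0$, while $p_v\delta_0=0$ whenever $\varphi(v)>0$.

**The choice of $K$.** Apply the Rips construction to obtain $K\to K_1$. The group $K$ is perfect. Since the kernel is finitely generated, $A$ is finitely presented as a $(K\times H)$-group. ∎

**Proof of Theorem A, (a)⇒(b),(c).** The group $G=A\rtimes(K\times H)$ is finitely presented and has abelianisation $H$. By Lemma 4, $\Sigma^1(G)=U$.

Apply the Rips construction to obtain $G'\to G$. The abelianisation is unchanged. Include generators of the kernel among those of $G'$. Then the subgraph $\{\varphi\ge0\}$ of the Cayley graph of $G'$ maps onto that of $G$ with connected fibres. Hence $\Sigma^1(G')=U$. ∎

For the remaining results we need an acyclic version of Proposition 5. Keep $Q=K\times H$, and put $BQ=BK\times T$.

**Proposition 6.** *There is a finite complex $Y\supset BQ$ of dimension at most $n+2$, with a retraction onto $BQ$, whose $Q$-cover $L$ is acyclic, and such that for $\varphi\neq0$:*

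1. *if $\varphi\in U$, then $\varphi\in\Sigma^1(Y)$;*
2. *if $\varphi\notin U$, some non-trivial homomorphism from $\pi_1L$ kills all loops lying at sufficiently large height.*

*Proof.* Let $S=SL_2(\mathbb F_8)$. This is a simple group, generated by involutions, with $H_1(S)=H_2(S)=0$. Let $\Pi$ be the free product of copies $S_q$ of $S$, indexed and permuted by $Q$.

Each defining relator $r$ of $A$ is a word in the ${}^qa$, with $q$ in a finite set $I_r$. Let $\Delta_r\subset\mathbb F_2^{I_r}$ be the set of non-zero vectors $c$ for which the substitution ${}^qa\mapsto c_q$ kills $r$. Define
$$\theta_r:\mathop{\ast}_{q\in I_r}S_q\longrightarrow S^{\Delta_r},\qquad s_q\longmapsto(s^{c_q})_{c\in\Delta_r}.$$
This map is onto. Indeed, consider the subsets of $\Delta_r$ whose diagonal copy of $S$ lies in the image. They are closed under intersections, by taking commutators, and hence under differences. They include the sets $\{c:c_q=1\}$, which cover $\Delta_r$ and separate its points. So they include all singletons.

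Let $\mathcal K$ be the normal closure in $\Pi$ of all $Q$-translates of the groups $\ker\theta_r$. Then $P=\Pi/\mathcal K$ is a perfect, finitely presented $Q$-group, generated by $S_1$. Since $H_2(S^{\Delta_r})=0$, the five-term sequence gives $\ker\theta_r\subset[\Pi,\ker\theta_r]$. Therefore $H_2(P)=\mathcal K/[\Pi,\mathcal K]=0$.

For every involution $s\in S_1$, the assignment $a\mapsto s$ defines a $Q$-homomorphism $A\to P$. So if $\varphi\in U$, then $S_1\subset P_{\varphi>0}$, and $\varphi\in\Sigma^1(P\rtimes Q)$. If $\varphi\notin U$, then $s_q\mapsto s^{\lambda({}^qa)}$ defines a surjection $P\to S$ that kills $P_{\varphi>0}$.

Attach to $BQ$ a loop for each element of $S_1$, and finitely many 2-cells, to obtain fundamental group $P\rtimes Q$. The relative chain complex of the $Q$-cover is a map $C_2\to C_1$ of finitely generated free $\mathbb ZQ$-modules. It is onto because $P$ is perfect. Its kernel, which is $H_2$ of the cover, is thus finitely generated and stably free. Wedge on 2-spheres to make it free.

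Since $H_2(P)=0$, Hopf's theorem shows that a basis is represented by spheres. Attach 3-cells along these to obtain $Y$. Then $L$ is acyclic and $\pi_1L=P$. Loops at large height are conjugate into $P_{\varphi>0}$, which gives 2. The retraction exists because $BQ$ is aspherical. ∎

## 4. Aspherical complexes

### 4.1 A flag lemma

Let $V$ be a polyhedron with a locally finite family of subpolyhedra $V_s$. Suppose that each $s$ has a *colour* in $\{1,\dots,d\}$, and that distinct members of the same colour are disjoint. Let $\mathcal N$ be the nerve. Put
$$V_\sigma=\bigcap_{s\in\sigma}V_s,\qquad V_\emptyset=V,\qquad V^*=\bigcup_s V_s.$$
For a pair $(J,J_0)$, define
$$J^\sigma=\{x\in J^d:x_i\in J_0\text{ unless }i\text{ is a colour of }\sigma\},\qquad V(J,J_0)=\bigcup_\sigma V_\sigma\times J^\sigma .$$
The union is taken in $V\times J^d$, over all simplices of $\mathcal N$ including $\emptyset$. We identify $V$ with $V\times\{o\}$ for a fixed $o\in J_0^d$.

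**Lemma 7.** *Suppose that $\mathcal N$ is flag, and that $V$ and all non-empty $V_\sigma$ are contractible. Let $(J,J_0)$ be $(T,0)$, or be $([-1,1],\{\pm1\})$ with every colour occurring.*

1. *$V(J,J_0)$ is naturally homotopy equivalent to the non-positively curved cube complex $\mathcal C=\operatorname{colim}_\sigma J^\sigma$. In particular, it is aspherical.*
2. *Fix a lift of $V$ to the universal cover. Then $V^*$ is a retract of the complement of $V\setminus V^*$.*

*Proof.* The projections $V_\sigma\times J^\sigma\to J^\sigma$ define a map $\kappa$ to $\mathcal C$. Add the pieces in order of $\dim\sigma$. Each is attached along $V_\sigma\times\bigcup_{\sigma'\subsetneq\sigma}J^{\sigma'}$, so $\kappa$ is a homotopy equivalence by induction. In the first case, $\mathcal C$ is the Salvetti complex of a graph product of copies of $\mathbb Z^n$. In the second, all its vertex links are $\mathcal N$. This proves 1.

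Lift $\kappa$ to the universal covers, and let $x_0$ be the vertex to which the chosen lift of $V$ maps. Geodesic projection to the link of $x_0$, followed by the map recording labels of edges, gives a map $u:\widetilde{\mathcal C}\setminus\{x_0\}\to\mathcal N$.

By the nerve theorem, applied to regular neighbourhoods of the $V_s$, there is a homotopy equivalence $\nu:V^*\to\mathcal N$ whose $s$-th coordinate is positive on $V_s$.

Let $z$ lie in the complement of $V\setminus V^*$, over the point $(v,x)$. Let $t$ be the distance from $\kappa(z)$ to $x_0$, using unit cubes. If $0<t<1/3$, then $v\in V^*$, and $\nu(v)$ and $u\kappa(z)$ lie in a common simplex. Send $z$ to $(1-3t)\nu(v)+3t\,u\kappa(z)$ if $t<1/3$, and to $u\kappa(z)$ otherwise.

This extends $\nu$ continuously. Composing with a homotopy inverse of $\nu$ and applying homotopy extension gives the retraction. ∎

### 4.2 Torus complexes

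A *torus complex* is given by the following PL data:

- a compact connected polyhedron $B$, covered by finitely many subpolyhedra $B_i$;
- principal $T$-bundles $\eta_i\to B$, with sections $s_i$ over the closure of $B\setminus B_i$;
- a map $f$ from the fibre product of the $\eta_i$ to $T$, satisfying $f(e+(\theta_i))=f(e)+\sum\theta_i$.

Its underlying space $\mathcal T$ consists of the points $e$ of the fibre product, over $b\in B$, with $e_i=s_i(b)$ whenever $b\notin B_i$.

The fibre of $\mathcal T$ over $b$ is a torus $T^I$, where $I=\{i:b\in B_i\}\ne\emptyset$. By Lemma 2, **$\mathcal T$ is $f^*\varphi$-movable for every $\varphi\ne0$.**

Here is the basic example. Let $Y$ be a finite connected flag complex, with vertices coloured by $1,\dots,d$ so that adjacent vertices have different colours. Let $Y\to BQ$ be a $\pi_1$-surjective map to a finite aspherical complex. Let $C$ be its mapping cylinder, and let $L\subset\widetilde C$ be the $Q$-cover of $Y$. Using the subpolyhedra $D_v\subset Y\subset C$, put
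$$\mathcal T_0=Y(T,0),\qquad X_0=C(T,0)=C\cup_Y\mathcal T_0 .$$
Given a map $g:C\to T$, put $f(y,\theta)=g(y)+\sum\theta_i$. Then $\mathcal T_0$ is a torus complex over $Y$ with trivial bundles.

The $Q$-cover of $X_0$ is $\widetilde C(T,0)$, so Lemma 7 applies with $V^*=L$. It shows that $\pi_1X_0$ is the semidirect product of $Q$ with the graph product of copies of $\mathbb Z^n$ over $L$. It also gives the following properties for $(X,\mathcal T)=(X_0,\mathcal T_0)$.

**(X1)** $X=C\cup_Y\mathcal T$ is aspherical. Both $C$ and the torus fibres of $\mathcal T$ are $\pi_1$-injective in $X$.

**(X2)** For a lift $\widetilde C\subset\widetilde X$, the complex $L$ is a retract of $\widetilde X\setminus(\widetilde C\setminus L)$.

### 4.3 The obstruction

**Lemma 8.** *Let $X$ be a finite complex containing $C\cup_Y\mathcal T$, with $C$ $\pi_1$-injective and $C\setminus Y$ open, and satisfying (X2). Let $\xi$ be a class on a finite cover $X'$ for which the preimage of $\mathcal T$ is movable. Suppose that a non-trivial homomorphism $\mu:\pi_1L\to S$, to any group $S$, kills all loops at sufficiently large height. Then $\xi\notin\Sigma^2(X')$.*

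*Proof.* Realise $\mu$ by a map $L\to BS$. By (X2), it extends over $O=\widetilde X\setminus(\widetilde C\setminus L)$.

Let $C'$ be the union of the closed cells of $\widetilde C$ meeting $\{h\ge r\}$. For large $r$, the map is null-homotopic on $C'\cap L$, so it extends over $C'$. It is now defined on $O\cup\{h\ge r\}$.

Suppose that $\xi\in\Sigma^2(X')$, with constant $c$ as in §2. Take a loop $\gamma$ in $L$ with $\mu(\gamma)\ne1$. The preimage of $\mathcal T$ lies in $O$. Within it, push $\gamma$ to an edge loop $\gamma'$ at height at least $r+c$. The image of $\gamma'$ in $BS$ is essential.

On the other hand, $\gamma'$ bounds a disc in $\widetilde X$. Pushing this disc upwards shows that $\gamma'$ is null-homotopic in $\{h\ge r\}$. This is a contradiction. ∎

### 4.4 Removing the extra cohomology

Now let $Q=K\times H$ with $K$ perfect and of type F, and let $Y$ retract onto $BQ=BK\times T$. Up to homotopy, we may take $Y$ to be a barycentric subdivision, coloured by dimension, in which $Y_0=\{\mathrm{pt}\}\times T$ is a full subcomplex. Let $g$ be the projection to $T$.

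**Lemma 9.** *There is a torus complex $\mathcal T\supset\mathcal T_0$ such that $X=C\cup_Y\mathcal T$ satisfies (X1) and (X2), and $f^*:H^1(T;\mathbb Z)\to H^1(X;\mathbb Z)$ is an isomorphism.*

*Proof.* Let $F=(S^1)^3/(\mathbb Z/2)^2$ be the Hantzsche–Wendt flat 3-manifold, which has $b_1=0$. Then $\Lambda=F^n$ has $b_1=0$ and contains a $\pi_1$-injective copy of $T$.

Over $\Lambda'=\Lambda\cup_T\Lambda$, let $\Theta$ be the principal $(T\times T)$-bundle with clutching map
$$(y,\theta,\theta')\mapsto(y,\theta+y,\theta'-y).$$
It is aspherical, and $\theta+\theta'$ defines a map $\Theta\to T$. By Mayer–Vietoris, every class in $H^1(\Theta;\mathbb R)$ is pulled back by this map.

We enlarge the base $Y$ in two steps.

First, glue $\Lambda$ to $Y$ along $T=Y_0$, and introduce a new colour $0$ with $B_0=\Lambda$. The bundle $\eta_0$ is trivial over $Y$ and over $\Lambda$, clutched by $(y,\theta)\mapsto(y,\theta+y)$. The other bundles remain trivial. Put $f=g+\sum\theta_i$ over $Y$ and $f=\sum\theta_i$ over $\Lambda$.

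Second, consider the following triples $(y,i,j)$: the midpoint of each edge of $Y$, with the colours of its ends; and one vertex of $Y_0$, with its own colour and the colour $0$. For each triple, wedge a copy of $\Lambda'$ at $y$ and add it to $B_i$ and $B_j$. Over this copy, let $\eta_i\times\eta_j$ be $\Theta$, and let the other bundles be trivial. The map $f$ extends. All sections are taken to be zero.

Let $\mathcal T_1$ be the part of $\mathcal T_0$ over $Y_0$. Then $X$ is obtained from $X_0$ by successively attaching:

- $\mathcal T_1\times T$, along $\mathcal T_1$;
- $\Lambda\times T$, along $Y_0\times T$;
- the copies of $\Theta$, each along a fibre.

Each attaching space is connected, aspherical, and $\pi_1$-injective on both sides. Only $\mathcal T_1$ needs comment. A component of its preimage in the $Q$-cover is $L_0(T,0)$, where $L_0\cong\mathbb R^n$ is a full subcomplex of $L$. By Lemma 7, this is equivalent to the corresponding Salvetti subcomplex, which is a retract.

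So (X1) holds. At each step, the new universal cover is a tree of contractible spaces. It retracts onto the old one by sending each branch into the contractible space along which it is attached. This preserves (X2).

Finally, let $\xi\in H^1(X;\mathbb R)$. Subtracting a class from $T$, assume that $\xi$ vanishes on the torus of colour $0$. Since $Y$ is connected, $\xi$ then vanishes on all vertex tori and on all copies of $\Theta$. It also vanishes on $\Lambda\times T$, hence on $Y_0$, and hence on $Q$. So $\xi=0$. As $f$ is $\pi_1$-surjective, the integral statement follows. ∎

**Proposition 10.** *If $Y$ is as in Proposition 6, then $\Sigma^k(X)=U$ for all $2\le k\le\infty$.*

*Proof.* If $\varphi\notin U$, Lemma 8 gives $\varphi\notin\Sigma^2(X)$.

Let $\varphi\in U$. Both $C$ and $\mathcal T$ are movable, and $\varphi\in\Sigma^1(Y)$. By Lemma 1, $\varphi\in\Sigma^2(X)$. With $G=\pi_1X$, (S3) and excision give
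$$H_*(X;\widehat{\mathbb ZG})=H_*(X,\mathcal T;\widehat{\mathbb ZG})=H_*(C,Y;\widehat{\mathbb ZG}).\tag{3}$$
This vanishes because $L$ is acyclic. Now apply (S4). ∎

This proves (a)⇒(d) in Theorem A.

**Proof of Theorem A, (a)⇒(e).** The abelianisation $A^{ab}=\mathbb ZQ/\mathcal I$ is a finitely presented cyclic module. Form $Y$ from $BQ\vee S^{k-1}$ by attaching $k$-cells so that the relative chain complex presents $A^{ab}$. Let $X$ be given by Lemma 9, and put $G=\pi_1X$.

By (3), $H_i(X;\widehat{\mathbb ZG})=H_{i-1}(Y,BQ;\widehat{\mathbb ZG})$. This is zero for $i<k$, and equals $\widehat{\mathbb ZG}/\widehat{\mathbb ZG}\,\mathcal I$ for $i=k$.

If $\varphi\in U$, then $\mathcal I$ contains an element $1-x$ with $x$ supported in $\{\varphi>0\}$. This is a unit in the Novikov ring, so the quotient vanishes.

Conversely, suppose that $1=\sum y_ir_i$ with $y_i\in\widehat{\mathbb ZG}$ and $r_i\in\mathcal I$. Restrict the supports of the $y_i$ to $Q$, and truncate them at a large height. This produces an element $1-x\in\mathcal I$ as above. Proposition 5(2) then forces $\varphi\in U$. ∎

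## 5. Closed aspherical manifolds

In this section $L$ is acyclic, and $(X,\mathcal T)$ is either $(X_0,\mathcal T_0)$ or the pair of Lemma 9. Put $G=\pi_1X$. The map $\pi_1\mathcal T\to G$ is onto, and $H_*(X,\mathcal T;\mathbb ZG)=0$. In particular, its kernel is perfect.

**Proposition 11.** *There are a compact stably parallelisable PL manifold $W$, a homotopy equivalence $W\to X$ taking $\partial W$ into $\mathcal T$, and a PL surjection $\Phi:\partial W\to Z$ with the following property. Each fibre is the product of a cube and a torus $T^I$, with $I\ne\emptyset$. Its fundamental group maps isomorphically onto that of a coordinate subtorus of a fibre of $\mathcal T$.*

*Proof.* **Thickening.** Embed the base $B$ in a Euclidean space of dimension at least 6, and let $\hat B$ be a regular neighbourhood. Pull back all the data by a PL retraction $\hat B\to B$. The fibre product $E$ of the pulled-back bundles is a principal torus bundle over $\hat B$. It is therefore a stably parallelisable manifold, and it contains $\mathcal T$ in its interior.

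Identify $T$ with $(\partial[0,1]^2)^n\subset\mathbb R^{2n}$, with $0$ at the origin. For $\rho\in[0,1]$, let $c_\rho:T\to\mathbb R^{2n}$ replace each coordinate $x$ by $\min(x,\rho)$. Then $c_0$ is constant. For $\rho>0$, the non-empty fibres of $c_\rho$ are products of arcs and points, and $c_\rho^{-1}(0)=\{0\}$.

Choose PL functions $\rho_i:\hat B\to[0,1]$ whose zero sets are the preimages of the $B_i$. For $e\in E$ over $b$, define
$$\Phi(e)=\Big(b,\ \big(c_{\rho_i(b)}(e_i-s_i(b))\big)_i\Big),$$
where the $i$-th entry means $0$ when $\rho_i(b)=0$. This map is PL. Its fibres are products of a cube and a torus $T^I$ with $I\neq\emptyset$. Moreover, $\mathcal T=\Phi^{-1}(B\times0)$.

Triangulate so that $\Phi$ is simplicial and $B\times0$ is full in the image. Let $\beta$ be the simplicial function on the image that is $0$ at the vertices of $B\times0$ and $1$ at all others. Then $N=(\beta\Phi)^{-1}[0,\tfrac12]$ is a regular neighbourhood of $\mathcal T$, and $\partial N$ is a union of fibres of $\Phi$.

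The linear deformation retraction $N\to\mathcal T$ carries each fibre of $\Phi$ into a fibre of $\mathcal T$. It does so over a segment in $\hat B$, over which $E$ is trivial. So on fundamental groups it is a coordinate inclusion.

**Surgery.** We perform the plus construction in the interior of $N$. The kernel of $\pi_1N\to G$ is perfect and is normally generated by finitely many elements.

Attach 2-handles to $N\times[0,1]$ along circles in $\operatorname{int}N\times\{1\}$ representing these elements. Choose the framings so that the stable framing of $N$ extends. Because the kernel is perfect, the relative classes of the handles, with $\mathbb ZG$ coefficients, are represented by 2-spheres. By general position, these can be disjointly embedded in the new top boundary. Their normal bundles are stably trivial, hence trivial. Attach 3-handles along them.

The result is a stably parallelisable cobordism $N'$ from $N$ to a manifold $W$ with $\partial W=\partial N$. It satisfies $\pi_1N'=G$ and $H_*(N',N;\mathbb ZG)=0$. Hence $N\to\mathcal T\subset X$ extends to a homotopy equivalence $N'\to X$.

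The dual handles have index at least 3, so $\pi_1W=G$. Lefschetz duality gives $H_*(N',W;\mathbb ZG)=0$. Thus $W\to N'$ is a homotopy equivalence. Take $Z=\Phi(\partial N)$. ∎

We now close up $W$. Make $\Phi:\partial W\to Z$ simplicial. Let $Z'$ be the barycentric subdivision of $Z$, with vertices coloured $1,\dots,\ell$ in order of dimension. Subdivide $\partial W$ so that $\Phi$ is also simplicial onto $Z'$. For each vertex $s$ of $Z'$, put $W_s=\Phi^{-1}(D_s)$.

By Lemma 2, each face $W_\sigma$ with $\sigma\ne\emptyset$ is homotopy equivalent to a torus. It is $\pi_1$-injective in $W$, and it is $f^*\varphi$-movable for every $\varphi\ne0$.

**Proposition 12.** *For a compact smooth manifold $J$ with non-empty boundary, $W(J,\partial J)$ is a closed smoothable manifold. The manifold $M_1=W([-1,1],\{\pm1\})$ is aspherical.*

*Proof.* Let $x\in\partial W$ and $\sigma=\{s:x\in W_s\}$. The simplex carrying $x$ has a vertex over each $s\in\sigma$. Shifting barycentric weight among these vertices gives a local PL product structure $\mathbb R^{|\sigma|-1}\times O$ on $\partial W$. The first factor records the differences of the corresponding coordinates of $\Phi$. The factor $O$ is a PL manifold, since its product with a Euclidean space is one.

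After adding a collar, $W$ is thus locally $[0,\infty)^\sigma\times O$, with the $W_s$ as coordinate facets.

Now $W(J,\partial J)\subset W\times J^\ell$ is defined by $\ell$ conditions. The $i$-th says that either the $i$-th $J$-coordinate lies in $\partial J$, or the $W$-coordinate lies in a facet of colour $i$. Locally, it replaces a factor $[0,\infty)\times J$, or a factor $J$, by its boundary.

Imposing the conditions one at a time, we pass at each step to a codimension-zero submanifold of the boundary. We end with a closed PL manifold. Its stable tangent microbundle is the restriction of that of $W\times J^\ell$, so it comes from a vector bundle. The manifold is therefore smoothable [HM].

For asphericity, we apply Lemma 7 to $\widetilde W$ and the components of the preimages of the $W_s$. Every component of the preimage of a face is contractible.

Let $s$ be the vertex of largest colour in a simplex $\sigma$ of $Z'$. The segment from $\hat\sigma$ to $s$ lies in $D_s$ and in a single open simplex of $Z$. By Lemma 2, the inclusion $W_\sigma\to W_s$ is a homotopy equivalence. So each lift of $W_s$ contains exactly one lift of $W_\sigma$. In particular:

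**(∗)** If $s'$ is adjacent to $s$ and has smaller colour, each lift of $W_s$ meets exactly one lift of $W_{s'}$.

A family of pairwise intersecting lifts lies over a simplex $\sigma$, since $Z'$ is flag. By (∗), its intersection is the unique lift of $W_\sigma$ inside the member of largest colour. Hence the nerve is flag, and all non-empty intersections are contractible. So the cover $\widetilde W([-1,1],\{\pm1\})$ of $M_1$ is aspherical. ∎

**Proof of Theorem B.** Fibred cones are symmetric, and they are effectively open by Lemma 3.

Conversely, let $U$ be effectively open. Take $X$ from Proposition 10 and $W$ from Proposition 11. Let
$$J=\big((S^1)^3\times[-1,1]\big)/(\mathbb Z/2)^2$$
be a twisted interval bundle over the Hantzsche–Wendt manifold $F$. Then
$$M_2=W(J,\partial J)=\big(M_1\times(S^1)^{3\ell}\big)/\Gamma,$$
where $\Gamma=(\mathbb Z/2)^{2\ell}$ acts freely. So $M_2$ is aspherical. Since $b_1(F)=0$ and $M_1/\Gamma$ deformation retracts onto $W$,
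$$H^1(M_2;\mathbb R)=H^1(M_1;\mathbb R)^\Gamma=H^1(W;\mathbb R)=\mathbb R^n .$$

Put $M=M_2\times F$. It has the same first cohomology and retracts onto $W$, so the integral lattices agree. The retraction also gives $\Sigma^2(M)\subset U$.

For $\varphi\in U$, the pieces $W_\sigma\times J^\sigma$ and their intersections are movable, including the piece with $\sigma=\emptyset$. By Lemma 1, $M$ is movable. Hence $\Sigma^k(M)=U$ for $2\le k\le\infty$, and $\mathcal F(M)\subset U\cap-U$.

We now use Latour's theorem [La], in the form given in [FGS]. On a closed smooth manifold of dimension at least 6, a non-zero class $\xi$ contains a nowhere-vanishing closed 1-form if and only if $\pm\xi\in\Sigma^\infty(M)$ and the torsion of the acyclic Novikov complex vanishes in the Novikov Whitehead group.

Let $\varphi\in U\cap-U$. Filtering by the cells of $F$ shows that the torsion of $M$ is $\chi(F)$ times the image of the torsion of $M_2$. It vanishes because $\chi(F)=0$. Therefore $\mathcal F(M)=U\cap-U$, which equals $U$ when $U$ is symmetric.

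Finally, $\dim B\le3n$ and there are at most $n+4$ bundles $\eta_i$. So $\dim W=O(n^2)$. Since $\ell\le\dim W$, we have $\dim M=\dim W+3\ell+3=O(n^2)$. ∎

## 6. Proof of Theorem C

Take $n=1$ and $Q=1$ in §4.2, with $g$ constant. Let $Y=L$ be a finite connected flag complex with $\pi_1L\ne1$. Then $X=X_0$ is a classifying space for $A_L$. Write $\chi$ for the class of $f:X\to S^1$.

For the manifold statement, choose $L$ also acyclic, and let $M=M_1$ be given by §5. Pull $\chi$ back to $M$ by the retraction $M\to W$.

**Property 3.** We first treat $A_L$. Suppose that $\xi\in\Sigma^2(X')$ for a finite cover $X'$. The class $\chi$ is non-zero on every lifted torus fibre of $\mathcal T_0$, and these fibres fall into finitely many homotopy classes. By openness, we may replace $\xi$ by $\xi+\varepsilon\chi$ and assume that $\xi$ is non-zero on all of them.

The preimage of $\mathcal T_0$ is then movable by Lemma 2. Since $L$ is compact, Lemma 8 applies with $\mu$ the identity of $\pi_1L$. This is a contradiction. So $\Sigma^2(X')=\emptyset$, and (S4) gives the claim for $A_L$.

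For $M$, use the homotopy equivalent complex
$$\hat X=(M\setminus\operatorname{int}W)\cup_{\partial W}X,$$
glued by the map $\partial W\to\mathcal T_0$. By Lemma 7(2), $\widetilde M\setminus\operatorname{int}\widetilde W$ retracts onto $\partial\widetilde W$. Replacing the other lifts of $W$ by lifts of $X$ is a homotopy equivalence relative to $\partial\widetilde W$.

Hence the universal cover of $\hat X$ retracts onto one lift $\widetilde X$, sending everything outside it into the preimage of $\mathcal T_0$. So $\hat X$ satisfies (X2), and the preceding argument applies unchanged.

**Property 2.** By (3), $W$ is acyclic over the Novikov rings of $\pm\chi$. So are the faces $W_\sigma$, because they are movable. Mayer–Vietoris for the pieces $W_\sigma\times[-1,1]^\sigma$ shows that $M$ is acyclic over both Novikov rings. By (S4), $\ker\chi$ is of type FP. The $L^2$-Betti numbers over all fields then vanish by the generalised mapping torus theorem [K2].

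**Property 1.** For a finitely generated group $G$, put $G_0=G$ and
$$G_{i+1}=\ker\big(G_i\to(H_1(G_i)/\text{torsion})\otimes\mathbb F_2\big).$$
Every homomorphism respects these filtrations. The group is *RFR2* if $\bigcap G_i=1$, and this implies RFRS. Finitely generated right-angled Artin groups are RFR2, and every retract $R$ of an RFR2 group satisfies $\bigcap_iG_iR=R$ [KS].

It suffices to show that every non-trivial element of $\pi_1M$ survives in some finitely generated RFR2 group.

Write $A=A_L=\pi_1W$. Let $\mathcal N$ be the nerve of the lifted facets in $\widetilde W$, and let $\mathcal C$ be the cube complex of Lemma 7. The group $A$ acts on $\mathcal C$ fixing its vertices, and $\pi_1M=\pi_1\mathcal C\rtimes A$.

Orient the edges of $\mathcal C$ from $-1$ to $1$, and label them by vertices of $\mathcal N$. This defines an $A$-equivariant local isometry to the Salvetti complex of $\mathcal N$. Hence
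$$\pi_1M\le A_{\mathcal N}\rtimes A .$$

Let $A^{(i)}$ be the right-angled Artin group of the finite graph $\mathcal N^{(1)}/A_i$. The group $A^{(i)}\rtimes A$ is RFR2, because the $i$-th term of its filtration lies in the direct product $A^{(i)}\times A_i$. So it remains to show that each non-trivial $x\in A_{\mathcal N}$ survives in some $A^{(i)}$.

The element $x$ involves a finite set $\mathcal S$ of vertices. Let $\mathcal S'$ consist of these vertices and all their neighbours of smaller colour. By (∗), $\mathcal S'$ is finite.

By Proposition 11, vertex stabilisers in $A$ are conjugates of subgroups generated by simplices of $L$. These are retracts. Hence $\mathcal S'$ injects into $\mathcal N^{(1)}/A_i$ for large $i$.

Suppose that $s,t\in\mathcal S$ become adjacent in this quotient, with $t$ of smaller colour. Then $s$ is adjacent to $gt$ for some $g\in A_i$. So $gt\in\mathcal S'$, and injectivity gives $gt=t$. Thus $\mathcal S$ spans the same graph in the quotient as in $\mathcal N$, and $x$ survives. ∎

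**Questions left open.** The constructions say nothing about fibred cones in dimensions 4 and 5. They also leave open the possible shapes of $\Sigma^\infty(G;\mathbb Z)$ for groups of type F.
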